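\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip=6pt
\parindent=0pt

\title[Formation of Maxwellian tails]{On the formation of Maxwellian tails for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the tail of a solution to the Boltzmann equation with hard potentials relaxes to the Maxwellian $M$, with or without angular cutoff and for data of any size. Let $\gamma$ and $\nu$ be the kinetic and angular exponents of the kernel. If $\gamma+\nu<2$, equilibrium spreads in velocity behind a sharp front $|v|=Vt^{1/(2-\gamma-\nu)}$: the ratio $f/M$ tends uniformly to $1$ behind the front and to infinity ahead of it. We compute $V\in(0,\infty]$ and prove matching upper and lower pointwise bounds, whose exponent is an explicit solution of a Hamilton--Jacobi equation. Both depend on the solution through one number, and both are universal for solutions with no Maxwellian upper bound. If $\gamma+\nu\ge2$, every solution eventually lies between multiples of $M^{1+\eps}$ and $M^{1-\eps}$. The results hold for all finite entropy weak solutions of the homogeneous non-cutoff equation in three dimensions, and for uniformly smooth solutions on the torus.
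\end{abstract}

\maketitle

\section{Introduction}

The Boltzmann equation
\begin{equation}\label{be}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad t\ge0,\quad x\in\T^d,\quad v\in\R^d,\quad d\ge2,
\end{equation}
describes the particle density of a dilute gas. Solutions independent of $x$ are called homogeneous. The collision operator $Q$ has a kernel $|v-v_*|^\gamma b(\cos\theta)$, where $\theta$ is the deviation angle, and we consider hard potentials, $0<\gamma\le1$. For long-range forces $b$ behaves like $\theta^{1-d-\nu}$ with $0<\nu<2$; this is the non-cutoff case. We include integrable $b$, and in particular hard spheres, as the case $\nu=0$.

Solutions converge to a Maxwellian $M$. Convergence in norm, however, says little where $M$ is small. Even an exponential rate in $L^\infty$ gives $f/M\to1$ only for $|v|\le c\sqrt t$. How and when the rest of the tail reaches equilibrium is a classical question. It was studied for plasmas by MacDonald, Rosenbluth and Chuck \cite{MRC}, and for Maxwell molecules by Krook and Wu \cite{KW} and Bobylev \cite{Bo84}; see the review \cite{Er}. Gamba, Panferov and Villani \cite[Section 1]{GPV}, referring to \cite{AEP}, record as an open problem the characterization of the approach to equilibrium in classes of exponentially decaying functions.

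Rigorous work on tails has mostly concerned the persistence of bounds. For the homogeneous equation with cutoff, polynomial pointwise bounds go back to Carleman \cite{Ca} and Arkeryd \cite{Ar}, Gaussian moments to Bobylev \cite{Bo97}, and Maxwellian upper bounds to \cite{GPV}. Without cutoff, Gamba, Pavlovi\'c and Taskovi\'c \cite{GPT} obtained conditional pointwise bounds by $Ce^{-c|v|^p}$ for $p<4/(\nu+2)$, and their paper is our starting point. Fournier \cite{Fo} later proved that Gaussian moments propagate and that exponential moments of order $\min\{2,2\gamma/(2-\nu)\}$ are created. Polynomial bounds for inhomogeneous solutions are due to Imbert, Mouhot and Silvestre \cite{IMS1}, and lower bounds are proved in \cite{PW,Mo05,IMS2}. The upper and lower rates in these results do not match, and they do not approach the rate of $M$ as time grows. The closest result known to us is that of Lin, Wang and Wu \cite{LWW}, who quantify the passage from a polynomial to a Gaussian tail for hard spheres near equilibrium.

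In this paper we describe the relaxation of the whole tail, with no smallness assumption. Normalize $M$ to be a multiple of $e^{-E}$, where $E=|v|^2/2$. When $\gamma+\nu<2$, which covers all hard inverse power laws in three dimensions, we show that $f\approx e^{-\Phi(t,E)}$ on the logarithmic scale. Here $\Phi=E$ behind a front $|v|=Vt^{1/(2-\gamma-\nu)}$, while ahead of it $\Phi$ is an explicit self-similar solution of
\begin{equation}\label{HJ}
\partial_t\Phi=\kappa\,E^{(\gamma+\nu)/2}\big[\partial_E\Phi\,(1-\partial_E\Phi)\big]^{\nu/2}.
\end{equation}
Behind the front we prove the much stronger statement that $f/M\to1$ uniformly. The behavior changes at $\gamma+\nu=2$. From that value on, the tail forgets the initial datum, and every solution converges to $M$ in the weighted space $L^\infty(M^{-1+\eps})$.

We argue at the first point of contact between $f$ and a barrier, as in \cite{Si,GPT,IMS1}. The use of a Hamilton--Jacobi equation to locate a front is borrowed from reaction--diffusion theory \cite{ES}. The main estimate evaluates $Q(f,f)$ at a contact point with relative error $\eps$, uniformly over a class of weights that ranges from polynomials to Gaussians. It shows that the leading term comes from collisions of a fast particle with the thermalized bulk, which produce \eqref{HJ}. A second barrier, for $f-M$, then turns logarithmic accuracy into convergence of the ratio.

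\textbf{Organization of the paper:} Section \ref{sec:eq} introduces the equation, the class of solutions and the profile $\Phi$. The results are stated in Section \ref{sec:main}. Section \ref{sec:prev} collects the earlier results that we use, and Section \ref{sec:proof} proves the two theorems. Section \ref{sec:ex} contains examples and the proof of Corollary \ref{cor}. The appendices contain the calculus of the profile and the Maxwellian lower bounds.

\section{The Boltzmann equation and its tails}\label{sec:eq}

\subsection{The Boltzmann equation}
We write
\[
Q(F,G)(v)=\int_{\R^d}\int_{S^{d-1}}\big(F(v'_*)G(v')-F(v_*)G(v)\big)\,B\,d\sigma\,dv_*,
\]
where $B=|v-v_*|^\gamma b(\cos\theta)$ with $0<\gamma\le1$, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=v+v_*-v',\qquad\cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma .
\]
By the usual symmetrization we take $b=0$ for $\theta>\pi/2$. We assume that for some $\nu\in[0,2)$ and positive constants $b_0,b_1,b_*$,
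\begin{equation}\label{kernel}
b_0\le b(\cos\theta)\le b_1\theta^{1-d-\nu}\ \text{ on }(0,\tfrac\pi2],\qquad\lim_{s\to0}s^\nu\int_{\{\theta>s\}}b\,d\sigma=b_* .
\end{equation}
For $\nu=0$ the second condition is Grad's cutoff, and $b_*=\int b\,d\sigma$. For $\nu>0$ it holds when $\theta^{d-1+\nu}b$ has a positive limit at $0$. Throughout,
\[
E=E(v)=\tfrac12|v|^2,\qquad\mu=\gamma+\nu,\qquad\kappa=2^{\gamma/2-\nu}\,\Gamma(1-\tfrac\nu2)\,b_*,
\]
\[
H(E,a)=\kappa E^{\mu/2}\big(a(1-a)\big)^{\nu/2},\qquad0\le a\le1,
\]
with the convention $0^0=1$. The function $H$ is nonnegative and concave in $a$, so
\begin{equation}\label{Hconc}
H(E,\lambda a)\ge\lambda H(E,a)\qquad\text{for }0\le\lambda\le1.
\end{equation}

\subsection{Regular solutions}
Let $\T^d=\R^d/\mathbb Z^d$ and $\jb v=(1+|v|^2)^{1/2}$.

\begin{definition}\label{def:reg}
A smooth solution $f\ge0$ of \eqref{be} on $[0,\infty)\times\T^d\times\R^d$ is \emph{regular} if $\jb v^kD^j_{t,x,v}f$ is bounded for all $j,k\ge0$ and $\inf_{t,x}\int f\,dv>0$.
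\end{definition}

A change of frame and of units, which multiplies $b$ by a constant, lets us assume that $\iint(1,v,|v|^2)f\,dv\,dx=(1,0,d)$. The equilibrium is then $M=(2\pi)^{-d/2}e^{-E}$. We attach to $f$ the best rate in a time-uniform Maxwellian upper bound,
\begin{equation}\label{alpha}
\alpha=\sup\Big\{a\ge0:\ \sup_{t,x,v}f(t,x,v)\,e^{aE}<\infty\Big\}.
\end{equation}
Since $f\to M$ (see \eqref{conv}), we have $0\le\alpha\le1$. If $f(0)$ is not bounded by any Maxwellian, then $\alpha=0$.

\subsection{The profile}
Suppose $\mu<2$, and put $\beta=2/(2-\mu)$ and $\rho=2\gamma/(2-\nu)$. Note that $\rho<2$. For $0\le\alpha<a<1$ define
\begin{equation}\label{JSA}
\begin{gathered}
J(a)=\int_\alpha^a\Big(\frac{a(1-a)}{r(1-r)}\Big)^{\nu/\mu}dr,\\
S(a)=\frac2\mu\,\frac{J(a)}{(a(1-a))^{\nu/2}},\qquad A(a)=a+\frac{2-\mu}\mu J(a).
\end{gathered}
\end{equation}
There is exactly one $\hat a\in(\alpha,1)$ with $A(\hat a)=1$, and $S$ maps $(\alpha,\hat a]$ increasingly onto an interval $(0,s_\alpha]$. Define $\cA_\alpha:[0,\infty)\to[\alpha,1]$ by
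\[
\cA_\alpha(0)=\alpha,\qquad\cA_\alpha(S(a))=A(a)\ \text{ for }\alpha<a\le\hat a,\qquad\cA_\alpha=1\ \text{ on }[s_\alpha,\infty).
\]
For $\alpha=1$ put $\cA_1\equiv1$ and $s_1=0$. The \emph{profile} and the \emph{front constant} are
\begin{equation}\label{profile}
\Phi_\alpha(t,E)=E\,\cA_\alpha(s),\quad s=\kappa tE^{\mu/2-1},\qquad V_\alpha=\sqrt2\,(\kappa/s_\alpha)^{1/(2-\mu)}\in(0,\infty].
\end{equation}
Thus $\Phi_\alpha=E$ exactly when $|v|\le V_\alpha t^{1/(2-\mu)}$. These assertions and the next lemma are proved in Appendix \ref{ap:profile}.

\begin{lemma}\label{lem:profile}
\begin{itemize}
\item[(i)] $\Phi_\alpha$ is concave and nondecreasing in $E$. Where $s=S(a)<s_\alpha$, we have $\partial_E\Phi_\alpha=a$, $\partial_t\Phi_\alpha=H(E,a)$ and $\Phi_\alpha\le CaE$.
\item[(ii)] $\Phi_\alpha(t,E)\le\Phi_\alpha(\lambda t,E)\le\lambda^\beta\Phi_\alpha(t,E)$ for $\lambda\ge1$.
\item[(iii)] $\cA_\alpha$ depends continuously on $\alpha\in[0,1]$ in the uniform norm.
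\item[(iv)] If $\alpha=0$, then as $s\to0$,
\[
\partial_E\Phi_0\sim\Big(\frac{\gamma s}2\Big)^{\frac2{2-\nu}},\qquad\Phi_0\sim\frac{2-\nu}\gamma\Big(\frac{\gamma\kappa t}2\Big)^{\frac2{2-\nu}}E^{\rho/2}.
\]
\end{itemize}
\end{lemma}

\section{The main results}\label{sec:main}

We write $O(t^{-\infty})$ for a quantity that is $O(t^{-k})$ for every $k$ as $t\to\infty$.

\begin{theorem}[Profile and front]\label{thm1}
Assume \eqref{kernel}, $0<\gamma\le1$ and $\gamma+\nu<2$. Let $f$ be a regular solution, and let $\alpha$ be given by \eqref{alpha}.
\begin{itemize}
\item[(a)] For every $\eps>0$ there are $C$ and $T$ such that for all $t\ge T$, $x\in\T^d$, $v\in\R^d$,
\begin{equation}\label{two}
C^{-1}e^{-\Phi_\alpha(t,E)-\eps E}\le f(t,x,v)\le Ce^{-(1-\eps)\Phi_\alpha(t,E)}.
\end{equation}
The left side can be replaced by $C^{-1}e^{-(1+\eps)\Phi_\alpha(t,E)}$ if $\alpha>0$, and also if $f(0)\ge c\,e^{-|v|^\rho/c}$ for some $c>0$.
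\item[(b)] If $0<V<V_\alpha$, then
\[
\sup_{x\in\T^d,\ |v|\le Vt^{1/(2-\gamma-\nu)}}\Big|\frac{f(t,x,v)}{M(v)}-1\Big|=O(t^{-\infty}).
\]
\item[(c)] If $V>V_\alpha$, there is $c>0$ such that for all large $t$,
\[
\inf_{x\in\T^d,\ |v|\ge Vt^{1/(2-\gamma-\nu)}}\frac{f(t,x,v)}{M(v)}\ge\exp(c\,t^\beta).
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Relaxation of the entire tail]\label{thm2}
Assume \eqref{kernel}, $0<\gamma\le1$ and $\gamma+\nu\ge2$. Let $f$ be a regular solution. For every $\eps\in(0,1)$ there are $C$ and $T$ such that
\[
C^{-1}M^{1+\eps}\le f(t)\le CM^{1-\eps}\qquad\text{for }t\ge T.
\]
Moreover, for every $\eps\in(0,1)$ and $k>0$,
\[
\sup_{x,v}\frac{|f-M|}{M^{1-\eps}}+\sup_{x,\ |v|\le t^k}\Big|\frac fM-1\Big|=O(t^{-\infty}).
\]
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] For $\gamma+\nu<2$, the norm $\|(f-M)/M^a\|_{L^\infty}$ tends to $0$ if $a<\alpha$, by interpolation. It is infinite for all large $t$ if $\alpha<a\le1$, by \eqref{two}. In particular, a solution with $\alpha<1/2$ eventually stays outside $L^2(M^{-1}dv)$, the space of the linearized theory. For $\gamma+\nu\ge2$ every solution enters this space and converges in it.
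\item[(2)] When $\alpha=0$, the profile and the front depend only on the kernel and on the equilibrium. By Lemma \ref{lem:profile}(iv), the far tail of $\Phi_0$ has Fournier's order $|v|^\rho$. The last sentence of (a) shows that its coefficient is optimal for large times.
\item[(3)] We do not compute $\alpha$ from the datum when it is positive. When $\alpha=1$ or $\gamma+\nu\ge2$, we bound the size of the thermalized region only from below.
\item[(4)] For inhomogeneous solutions regularity is a hypothesis. Theorem \ref{thm:reg}(a) derives it from bounds on the hydrodynamic fields.
\end{itemize}
\end{remark}

For the homogeneous non-cutoff equation no such hypothesis is needed. Weak solutions are understood as in \cite[Definition 1.1]{AMUXY}: they have finite entropy and conserve mass, momentum and energy.

\begin{corollary}\label{cor}
Let $d=3$, $0<\gamma\le1$ and $0<\nu<2$. Assume \eqref{kernel}, and that $\theta^{2+\nu}b$ has a positive limit at $0$. Let $f$ be any weak solution of the homogeneous equation, normalized as above. Then Theorem \ref{thm1} (if $\gamma+\nu<2$) or Theorem \ref{thm2} (if $\gamma+\nu\ge2$) applies to $f(1+\cdot)$. If $f(0)$ has a finite Gaussian moment, then $\alpha>0$.
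\end{corollary}

\section{Previous results and preliminary bounds}\label{sec:prev}

\subsection{Carleman representation}
Put $p=v'_*$, $u=p-v$ and $h=v'-v$. Then $h\perp u$ and $|h|=|u|\tan(\theta/2)\le|u|$. The change of variables of \cite{Ca} (see \cite{Si} and \cite[Section 2.1]{IMS1}) reads
\begin{equation}\label{carl}
B\,d\sigma\,dv_*=k_u(dh)\,dp,\qquad k_u(dh)=2^{d-1}|u|^{-1}|p-v'|^{\gamma+2-d}\,b(\cos\theta)\,dh,
\end{equation}
where $dh$ is Lebesgue measure on $u^\perp$. If one integrates first over $u\in h^\perp$ and then over $h\in\R^d$, the factor $|u|^{-1}$ becomes $|h|^{-1}$. Let $\tilde b=b\cos^{-d-\gamma}(\theta/2)$ and $c_b=\int(\tilde b-b)\,d\sigma\in(0,\infty)$. The cancellation lemma of \cite{ADVW} gives
\begin{equation}\label{Q}
Q(F,G)(v)=\int_{\R^d}F(p)\Big[\int_{u^\perp}\big(G(v+h)-G(v)\big)k_u(dh)+c_b|u|^\gamma G(v)\Big]dp .
\end{equation}
Integrals in $h$ are principal values, and $k_u$ is even. If $\bar\phi(r)$ is the mean of $\phi$ over the sphere of radius $r$ in $u^\perp$, polar coordinates give
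\begin{equation}\label{polar}
\int\phi(h)\,k_u(dh)=|u|^\gamma\int_{S^{d-1}}\bar\phi\big(|u|\tan\tfrac\theta2\big)\,\tilde b\,d\sigma .
\end{equation}
We use \eqref{kernel} mainly through
\begin{gather}
\int\min\{1,\lambda|h|^2\}\,k_u(dh)\le C\lambda^{\nu/2}|u|^\mu\qquad(\lambda>0),\label{K}\\
\int\big(1-e^{-y\tan^2(\theta/2)}\big)\tilde b\,d\sigma-c_b\sim b_*\Gamma(1-\tfrac\nu2)(y/4)^{\nu/2}\qquad(y\to\infty).\label{asym}
\end{gather}
Indeed, let $I(s)=\int_{\{\theta>s\}}b\,d\sigma\le Cs^{-\nu}$. Then \eqref{K} follows from the identity $\int\min\{1,y\theta^2\}b\,d\sigma=\int_0^1I(\sqrt{z/y})\,dz$. The left side of \eqref{asym} equals $\int_0^\infty e^{-z}I(2\arctan\sqrt{z/y})\,dz+o(1)$, and dominated convergence applies.

Since $v\cdot h=p\cdot h$, the change of energy in a collision is
\begin{equation}\label{Delta}
\Delta:=E(v+h)-E(v)=p\cdot h+\tfrac12|h|^2\ge-E(p).
\end{equation}

\subsection{Regularity and convergence}

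\begin{theorem}\label{thm:reg}
Let $0<\nu<2$, and suppose that $\theta^{d-1+\nu}b$ has a positive limit at $0$. Let $t_0>0$.
\begin{itemize}
\item[(a)] \cite[Theorem 1.2]{IS} Let $\mu\le2$, and let $f$ be a smooth global solution with rapid decay in $v$. Suppose that its mass, energy and entropy densities are bounded above and its mass density is bounded away from $0$. Then $f(t_0+\cdot)$ is regular.
\item[(b)] Let $d=3$, and let $f$ be a homogeneous weak solution. All its moments are bounded on $[t_0,\infty)$ \cite{LM}. Consequently $f\in L^\infty([t_0,T];\mathcal S)$ for all $T$ \cite[Theorem 1.2]{AMUXY}, and in fact $f\in L^\infty([t_0,\infty);\mathcal S)$ \cite[Theorem 1.1]{CH}.
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Theorem 2]{DV}}]\label{thm:DV}
A regular solution that is bounded below by a fixed Maxwellian for $t\ge1$ satisfies
\begin{equation}\label{conv}
\|f(t)-M\|_{L^\infty_{x,v}}=O(t^{-\infty}).
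\end{equation}
\end{theorem}

\subsection{Lower bounds}
Appendix \ref{ap:lower} proves the next statement by following the constants in the spreading method of \cite{PW,Mo05,IMS2}. Part (i) is classical. It shows that \eqref{conv} holds for every regular solution.

\begin{proposition}\label{prop:lower}
Let $f$ be a regular solution.
\begin{itemize}
\item[(i)] $f$ is bounded below by a fixed Maxwellian for $t\ge1$.
\item[(ii)] For every $a>1$ there are $c>0$ and $T$ such that $f(t)\ge ce^{-aE}$ for $t\ge T$.
\item[(iii)] For every $a>\alpha$ there are $c>0$ and $t_0$ such that $f(t_0)\ge ce^{-aE}$.
\end{itemize}
\end{proposition}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}

In this section $f$ is a regular solution. All constants may depend on $d$, on the kernel and on $f$.

\subsection{Setting up the contact argument}
Let $D=\partial_t+v\cdot\nabla_x$, with the time derivative taken from the left. Suppose $f$ meets a barrier $\phi$ for the first time at $(t,x,v)$. At that point $Q(f,f)=Df\ge D\phi$ if $\phi$ lies above $f$, and $Q(f,f)\le D\phi$ if $\phi$ lies below $f$. In the second case, dropping the last term of \eqref{Q} gives
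\begin{equation}\label{touch}
Q(f,f)(v)\ge\iint f(p)\big(\phi(v+h)-\phi(v)\big)k_u(dh)dp+\iint f(p)(f-\phi)(v+h)\,k_u(dh)dp,
\end{equation}
and the last integrand is nonnegative.

\subsection{Collisions with the bulk}
For $a\ge0$ let
\[
K_a(p)=\int(e^{-a\Delta}-1)\,k_u(dh)+c_b|u|^\gamma,
\]
so that $Q(F,e^{-aE})=e^{-aE}\int FK_a\,dp$. Put $z=\sqrt a\,|h|$ and $\xi=\sqrt a\,p$. By \eqref{Delta}, the spherical mean of $e^{-a\Delta}-1$ is
\[
\varphi=e^{-z^2/2}\operatorname*{mean}_{\omega\perp u,\ |\omega|=1}\cosh(z\,\xi\cdot\omega)-1 .
\]
The function $z\mapsto e^{-z\xi\cdot\omega-z^2/2}$ and its second derivative are bounded by $e^{|\xi|^2/2}$. Hence
\begin{equation}\label{phi}
-\min\{1,z^2\}\le\varphi\le e^{aE(p)}\min\{1,z^2\},
\end{equation}
and \eqref{K} gives
\begin{equation}\label{Ka}
-Ca^{\nu/2}|u|^\mu\le K_a(p)-c_b|u|^\gamma\le Ce^{aE(p)}a^{\nu/2}|u|^\mu .
\end{equation}

\begin{lemma}\label{lem:bulk}
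Let $\bar a<1$ and $\eps>0$. There is $P_0\ge1$ such that for every $P\ge P_0$ there is $R$ with the following property. If $t\ge R$, $|v|\ge R$ and $P_0/E\le a\le\bar a$, then
\[
\Big|\int_{|p|\le P}f(t,x,p)K_a(p)\,dp+H(E,a)\Big|\le\eps H(E,a).
\]
\end{lemma}

\begin{proof}
In this range of $a$,
\begin{equation}\label{size}
|v|^\gamma\le a^{\nu/2}|v|^\mu\le C_{\bar a}H(E,a).
\end{equation}
Express $K_a$ through $\varphi$ by \eqref{polar}. For $|\xi|\le P$, the quotient $\varphi/\min\{1,z^2\}$ is a bounded and uniformly continuous function of $(\xi,u/|u|,\log z)$, because it converges uniformly as $z\to0$ and as $z\to\infty$. We may therefore replace $u$ by $-v$ and, by \eqref{conv}, $f$ by $M$. By \eqref{K} and \eqref{size}, the error is $o(1)H$ as $R\to\infty$ with $P$ fixed.

Next extend the integration to all $p\in\R^d$. By \eqref{phi}, this costs at most $C_{\bar a}H\int_{|p|>P}e^{-(1-\bar a)E(p)}dp$. Since $\int M(p)e^{-ap\cdot h}dp=e^{a^2|h|^2/2}$, the result is
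\[
-|v|^\gamma\Big(\int\big(1-e^{-y\tan^2(\theta/2)}\big)\tilde b\,d\sigma-c_b\Big),\qquad y=a(1-a)E\ge(1-\bar a)P_0 .
\]
By \eqref{asym}, this is $-(1+o(1))H(E,a)$ as $P_0\to\infty$.
\end{proof}

\begin{lemma}[Contact from below]\label{lem:below}
Let $g=e^{-\Psi(E)}$ with $\Psi$ concave and nondecreasing, and let $\eta\ge0$. Suppose $f(t,x,\cdot)\ge g-\eta$, with equality at a point $v$ where $a=\Psi'(E)$ exists. Then:
\begin{itemize}
\item[(i)] $Q(f,f)(v)\ge-Ca^{\nu/2}\jb v^\mu g(v)$.
\item[(ii)] Given $\bar a<1$ and $\eps>0$, there is $R$ such that $Q(f,f)(v)\ge-(1+\eps)H(E,a)g(v)$ whenever $a\le\bar a$ and $t,|v|,aE\ge R$.
\end{itemize}
\end{lemma}

\begin{proof}
Concavity gives $g(v+h)\ge g(v)e^{-a\Delta}$. By \eqref{touch},
\[
Q(f,f)(v)\ge g(v)\int f(p)\big(K_a(p)-c_b|u|^\gamma\big)dp,
\]
and \eqref{Ka} yields (i). For (ii) with $\nu>0$, use Lemma \ref{lem:bulk} on $|p|\le P$. The term with $c_b$ is $O(|v|^\gamma)=O((aE)^{-\nu/2})H$. By \eqref{Ka} and \eqref{size}, the region $|p|>P$ contributes at least $-CP^{-1}H$. For $\nu=0$, drop the gain term instead: $Q(f,f)(v)\ge-b_*g(v)\int f(p)|u|^\gamma dp$. This suffices, because the last integral is $(1+o(1))|v|^\gamma$ and $H=b_*|v|^\gamma$.
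\end{proof}

\subsection{Splitting of the collision operator at an upper contact}
Let $\bar a<1$ and $C_0\ge1$. We call a continuous function $\Phi$ on $[0,\infty)$ \emph{$(\bar a,C_0)$-admissible} if it is concave, is $C^2$ on $(0,\infty)$, and satisfies
\[
\Phi(0)=0,\qquad0\le\Phi'\le\bar a,\qquad E|\Phi''|\le C_0\Phi' .
\]
Such a function is subadditive. The essential point in the next lemma is that $q$ and $R$ do not depend on $\Phi$.

\begin{lemma}[Contact from above]\label{lem:above}
Let $\bar a<1$, $C_0\ge1$ and $\eps\in(0,1)$. For every sufficiently large $q$ and every $N>0$ there is $R$ with the following property. Let $\Phi$ be $(\bar a,C_0)$-admissible and let $G=N(1+E)^{-q}e^{-\Phi(E)}$. If $t\ge R$ and $f(t,x,\cdot)\le G$, with equality at a point $|v|\ge R$, then
\[
Q(f,f)(v)<-(1-\eps)H\big(E,\Phi'(E)\big)G(v).
\]
\end{lemma}

\begin{proof}
We choose, in this order, a small $\eps_1$, a large $q$, a large $P$ depending on $N$, and a large $R$. Write $G=Ne^{-\Psi}$, and let $a=\Psi'(E)$ and $H=H(E,a)$. Then $q/(2E)\le a\le(1+\bar a)/2$, so \eqref{size} holds. Since $E|\Psi''|\le C_0\Psi'$, there is $C_1=C_1(C_0)$ such that
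\begin{equation}\label{Psi}
\Psi'\le C_1a,\qquad|\Psi''|\le C_1a/E\le C_1a^2\qquad\text{on }[E/64,\infty).
\end{equation}
Split \eqref{Q} as $Q(f,f)=Q_1+Q_2+Q_3$. Here $Q_1$ is the contribution of $|p|\le P$, $Q_3$ is the part of the double integral where $|p|>P$ and $|v+h|<|v|/8$, and $Q_2$ is the rest.

\emph{Estimating $Q_1$.} We claim that for $|p|\le P$,
\begin{equation}\label{lin}
e_0:=\frac{G(v+h)}{G(v)}-e^{-a\Delta}\le\eps_1\min\{1,a|h|^2\}.
\end{equation}
Since $\Delta\ge-P^2/2$, Taylor's formula and \eqref{Psi} give
\[
e_0\le\frac{G(v+h)}{G(v)}\,\frac{C_1a\Delta^2}E .
\]
There are three cases.
\begin{itemize}
\item If $\Delta\le0$, then $|\Delta|\le\min\{P^2,P|h|\}$, so $e_0\le C_Pa\min\{1,|h|^2\}/E$.
\item If $\Delta>0$ and $a|h|^2\le1$, then $e_0\le C_1a|h|^2(2P^2/E+1/q)$.
\item If $\Delta>0$ and $a|h|^2>1$, then $e_0\le2C_1q^{-1/2}$ as long as $a\Delta\le q^{1/4}$. For larger $\Delta$, monotonicity of $\Psi$ gives $e_0\le\exp(-q^{1/4})+2C_1q^{-1/2}$.
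\end{itemize}
This proves \eqref{lin}. Now $f(v+h)\le G(v+h)$, Lemma \ref{lem:bulk} and \eqref{K} yield
\[
Q_1\le-(1-C\eps_1)HG(v),
\]
where $C$ does not depend on $q$, $N$ or $P$.

\emph{Estimating $Q_2$.} Let $|r|\le1$ and $|v+rh|\ge|v|/8$. By \eqref{Delta} and subadditivity,
\begin{equation}\label{sub}
G(v+rh)\le64^qe^{\Phi(E(p))}G(v).
\end{equation}
If $a|h|^2\le1$, then $|h|\le|v|/\sqrt q\le|v|/2$, and \eqref{Psi} gives
\[
\frac{d^2}{dr^2}G(v+rh)\le(\Psi'^2-\Psi'')\,(p\cdot h+r|h|^2)^2\,G(v+rh)\le C\jb p^2a|h|^2G(v+rh).
\]
On this set we replace $f(v+h)$ by $G(v+h)$ and symmetrize in $h$. Where $a|h|^2>1$ we use \eqref{sub} with $r=1$. Since $f(p)e^{\Phi(E(p))}\le N(1+E(p))^{-q}$, we find from \eqref{K} and \eqref{size} that
\[
Q_2\le C_qN\,HG(v)\int_{|p|>P}\jb p^{2+\mu-2q}dp\le C_qNP^{-1}HG(v).
\]

\emph{Estimating $Q_3$.} Here $|h|\ge7|v|/8$ and $|p-v'|\ge\sqrt2|h|$, so $|p|\ge1.1|v|$. Therefore $f(p)\le2(|v|/|p|)^{2q}G(v)$. Moreover $|p-v'|\approx|p|$ and $\theta\approx|v|/|p|$. Drop the negative term and use \eqref{carl} in the other order, together with the upper bound in \eqref{kernel}:
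\begin{align*}
Q_3&\le CG(v)\,|v|^{\gamma+1-d}\int f(v')\int_{p\in v+h^\perp,\ |p|\ge1.1|v|}\Big(\frac{|v|}{|p|}\Big)^{2q-1-\mu}dp\,dv'\\
&\le C\,1.1^{-2q}\,|v|^\gamma G(v).
\end{align*}
The constant does not depend on $q$.

The three estimates give $Q(f,f)(v)\le-(1-\eps/2)H(E,a)G(v)$. Finally $a=\Phi'(E)+q/(1+E)$, so $H(E,a)$ is positive and at least $(1-\eps/2)H(E,\Phi'(E))$ for large $R$.
\end{proof}

\subsection{The upper bounds}

\begin{proposition}\label{prop:upper}
Let $\Phi(t,E)$ be continuous on $[0,\infty)^2$, be $C^1$ for $t,E>0$, and be $(\bar a,C_0)$-admissible for each $t$. Suppose that $\Phi(0,E)=a_0E$, where $a_0=0$ or $a_0<\alpha$, and that for some $\eps\in(0,1)$,
\begin{equation}\label{subsol}
\partial_t\Phi\le(1-\eps)H(E,\partial_E\Phi)\qquad\text{for }E\ge1.
\end{equation}
Then for every $q$ there are $N,T$ such that $f(T+t)\le N(1+E)^{-q}e^{-\Phi(t,E)}$ for $t\ge0$.
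\end{proposition}

\begin{proof}
For $n\ge1$ let $\Phi^{(n)}=n\log(1+\Phi/n)$. This function is $(\bar a,C_0+1)$-admissible, because $E\partial_E\Phi\le\Phi$. It satisfies \eqref{subsol}, by \eqref{Hconc}. Take $q$ large enough for Lemma \ref{lem:above}. Choose $N$ so that
\[
f\le\tfrac N2(1+E)^{-q}e^{-a_0E}\ \text{ at all times},\qquad M\le\tfrac N4(1+E)^{-q}e^{-\bar aE}.
\]
Let $R$ be given by that lemma. Choose $T\ge R$ so that $f\le2M$ for $t\ge T$ and $|v|\le R$.

The barrier $G_n=N(1+E)^{-q}e^{-\Phi^{(n)}(t-T,E)}$ lies strictly above $f$ at $t=T$ and on $|v|\le R$. It also does so for large $|v|$, uniformly in time, since $G_n\ge N(1+E)^{-q-n}$. At a first contact we would have
\[
Q(f,f)\ge\partial_tG_n\ge-(1-\eps)H(E,\partial_E\Phi^{(n)})G_n,
\]
contrary to Lemma \ref{lem:above}. Thus $f\le G_n$, and we let $n\to\infty$.
\end{proof}

\emph{The case $\mu<2$.} Take $a_0=0$ if $\alpha=0$, and $0<a_0<\alpha$ otherwise. Let $\eps<1/4$, let $\chi$ be a smooth probability density supported in $(1-2\eps,1-\eps)$, and set
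\[
\Phi(t,E)=(1-\eps)\int\Phi_{a_0}(\lambda t,E)\,\chi(\lambda)\,d\lambda .
\]
This is $E$ times a mollified function of $s$, so it is smooth for $t,E>0$. It is concave in $E$, with slope at most $1-\eps$.

Write $\partial_E\Phi_{a_0}=a(s)$ and $\partial_E\Phi=\tilde a(s)$. The function $a$ is nondecreasing and satisfies $a(s)\le Ca(s/2)$. This is clear for $a_0>0$ and follows from Lemma \ref{lem:profile}(iv) for $a_0=0$. Hence
\[
E|\partial_E^2\Phi|\le s\tilde a'(s)\le C_\chi a(s)\le C_0\tilde a(s),
\]
and $\Phi$ is admissible. Since $\partial_t\Phi_{a_0}\le H(E,\partial_E\Phi_{a_0})$ on both sides of the front, Jensen's inequality and \eqref{Hconc} give \eqref{subsol}. Proposition \ref{prop:upper} therefore applies.

By Lemma \ref{lem:profile}(ii), $\Phi(t-T,E)\ge(1-\eps)(1-3\eps)^\beta\Phi_{a_0}(t,E)$ for large $t$. If $\alpha>0$, Lemma \ref{lem:profile}(iii) gives $\Phi_{a_0}\ge(1-\eps)\Phi_\alpha$ for $a_0$ close to $\alpha$. After renaming $\eps$, we have for every $\eps>0$
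\begin{equation}\label{up1}
f\le C_\eps\jb v^{-d-4}e^{-(1-\eps)\Phi_\alpha(t,E)}\qquad\text{for }t\ge T_\eps .
\end{equation}

\emph{The case $\mu\ge2$.} Fix $\bar a<1$. Since $\nu<2$, the equation $a'=\frac12H(1,a)(\bar a-a)$ has a solution with $a(0)=0$ that increases to $\bar a$. The function $\Phi=a(t)E$ satisfies \eqref{subsol}, because $E\le E^{\mu/2}$ for $E\ge1$. Hence, for every $\eps>0$,
\begin{equation}\label{up2}
f\le C_\eps\jb v^{-d-4}e^{-(1-\eps)E}\qquad\text{for }t\ge T_\eps .
\end{equation}

\subsection{The lower bounds}
Let $\mu<2$. We compare $f$ with $g-\eta$, where $g=e^{-\Psi(t,E)}$ tends to $0$ at infinity, and then let $\eta\downarrow0$. For $\eta>0$, contact can occur only in a compact set of velocities.

\emph{Step 1: finite times.} By Lemma \ref{lem:below}(i), a bound $f\ge g$ persists if $\Psi$ is concave and nondecreasing in $E$ and $\partial_t\Psi>C(\partial_E\Psi)^{\nu/2}\jb v^\mu$. We use two choices:
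\[
\Psi=\big(a+\eps(t-t_0)\big)E+K(1+t-t_0),\qquad\Psi=Ke^{Kt}(1+E)^{\rho/2}.
\]
On a bounded time interval both satisfy the inequality for large $K$. For the first this is because $\mu<2$, and for the second because $(\rho-2)\nu/2+\mu=\rho$.

Now let $\alpha<a_0<1$, or let $a_0=0$ if $f(0)\ge ce^{-|v|^\rho/c}$. In the first case use Proposition \ref{prop:lower}(iii) and $\Phi_{a_0}\ge a_0E$. In the second use Lemma \ref{lem:profile}(iv). We find that for every large $T$ there are $c>0$ and $t_1$ such that
\begin{equation}\label{start}
f(T)\ge ce^{-\Phi_{a_0}(t_1,E)}.
\end{equation}
This remains true if $t_1$ is increased.

\emph{Step 2: large times.} Let $\hat a$ be the number associated with $a_0$, and take $\eps$ so small that $\bar a=(1+\eps)\hat a<1$. Let $R$ be given by Lemma \ref{lem:below}(ii) with $\eps/2$ in place of $\eps$. By Proposition \ref{prop:lower}(ii), we can choose $T\ge R$ and $c$ so that \eqref{start} holds and $f\ge ce^{-(1+\eps)E}$ for $t\ge T$. Set
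\[
g=c\exp\Big(-(1+\eps)\,\Phi_{a_0}\big(t_1+(1+\eps)(t-T),E\big)\Big).
\]
Then $f\ge g$ at $t=T$, and also wherever the profile equals $E$. A first contact with $g-\eta$ must therefore lie ahead of the front. There $a=(1+\eps)\partial_E\Phi_{a_0}\le\bar a$. If $t_1$ is large, then also $|v|\ge R$ and $aE\ge\Phi_{a_0}/C\ge R$. By Lemma \ref{lem:profile}(i) and \eqref{Hconc},
\[
Q(f,f)\le\partial_tg=-(1+\eps)^2H(E,\partial_E\Phi_{a_0})\,g\le-(1+\eps)H(E,a)\,g,
\]
which contradicts Lemma \ref{lem:below}(ii). Thus $f\ge g$. By Lemma \ref{lem:profile}(ii), for every $\eps>0$,
\begin{equation}\label{low}
f\ge c_\eps e^{-(1+\eps)\Phi_{a_0}(t,E)}\qquad\text{for }t\ge T_\eps .
\end{equation}

\subsection{Convergence of the ratio}
In this subsection $\mu$ is arbitrary. Let $\cQ(U,G)$ be the expression \eqref{Q} with $F=U$ and with the square bracket replaced by its absolute value. Thus $|Q(F,G)|\le\cQ(U,G)$ whenever $|F|\le U$.

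\begin{lemma}\label{lem:WZ}
Let $0<\eta<1/2$, $W=(1+E^2)M$ and $Z=e^{\eta E}M$. For large $|v|$,
\begin{align}
Q(M,W)+\cQ(W,M)&\le-c|v|^\gamma W,\label{W}\\
Q(M,Z)+\cQ(Z,M)&\le-\tfrac12H(E,1-\eta)Z,\label{Z}
\end{align}
\begin{equation}\label{WZ}
\cQ(W,W)\le C|v|^7W,\qquad\cQ(U,G)\le C|v|^3Z\quad\text{for }U,G\in\{W,Z\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $U,G\in\{M,W,Z\}$. By \eqref{Delta}, for $h\perp u$ with $|h|\le1$ we have
\[
|G(v+h)+G(v-h)-2G(v)|\le C|h|^2e^{2|p|}G(v).
\]
Hence, by \eqref{K} and \eqref{carl},
\begin{equation}\label{far}
\cQ(U,G)\le C|v|^\mu G(v)+\iint_{|v'-v|>1}U(v'_*)G(v')\,B\,d\sigma\,dv_* .
\end{equation}
Also $\int_{|v'-v|>1}B\,d\sigma\le C|v-v_*|^\mu$. Write $E'=E(v')$, and similarly $E_*$ and $E'_*$. The identity $E'+E'_*=E+E_*$, the bound $W\le CZ$ and $\mu<3$ give \eqref{WZ}.

Next, $Z(v'_*)M(v')=Z(v)Z(v_*)e^{-\eta E'}$ and $|v'|\ge|v-v_*|/\sqrt2-|v_*|$. Dominated convergence in \eqref{far} gives $\cQ(Z,M)=o(|v|^\mu)Z$. Lemma \ref{lem:bulk} for $f=M$, together with \eqref{Ka}, gives $Q(M,Z)\sim-H(E,1-\eta)Z$. This proves \eqref{Z}.

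For \eqref{W} we use the Povzner identity
\[
E'=E\cos^2\tfrac\theta2+E_*\sin^2\tfrac\theta2+\zeta,\qquad|\zeta|\le\sqrt{EE_*}\,\sin\theta,
\]
where $\zeta$ has mean zero for fixed $\theta$. It gives
\[
Q(M,W)=M\iint M(v_*)(E'^2-E^2)B\,d\sigma\,dv_*\sim|v|^\gamma W\int\big(\cos^4\tfrac\theta2-1\big)b\,d\sigma .
\]
Since $|v'_*|\le|v_*|+|v-v_*|\sin\frac\theta2$, formula \eqref{far} gives
\[
\cQ(W,M)\le|v|^\gamma W\Big(\int\sin^4\tfrac\theta2\;b\,d\sigma+o(1)\Big).
\]
Finally, $\cos^4\frac\theta2+\sin^4\frac\theta2<1$ on $(0,\pi/2]$.
\end{proof}

\begin{proposition}\label{prop:ratio}
Let $0<\lambda<1/4$, $K>0$ and $X=K\tau^m$. Here $m=\beta$ if $\mu<2$, and $m>0$ is arbitrary if $\mu\ge2$. Suppose that for every $\eps>0$ and all sufficiently large $\tau$,
\begin{equation}\label{hyp}
f(t,x,v)\le C_\eps\jb v^{-d-4}e^{-(1-\eps)\min\{E,X\}}\qquad\text{for }(1-\lambda)\tau\le t\le\tau .
\end{equation}
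Then $|f(\tau)/M-1|=O(\tau^{-\infty})$, uniformly on $\{E\le(1-3\lambda)X\}$.
\end{proposition}

\begin{proof}
Fix $k>4m$ and a small $\eta$, and let $\tau$ be large. Put $\delta=\tau^{-k}$ and $Y_0=4k\eta^{-1}\log\tau$. Let $Y(t)$ start from $Y_0$ at time $(1-\lambda)\tau$, solve
\[
\eta Y'=\tfrac14H(Y/2,1-\eta)
\]
until it reaches $(1-2\lambda)X$, and then stay constant. The time needed is at most
\[
C\eta^{1-\nu/2}\int_1^Xy^{-\mu/2}dy\le C'\eta^{1-\nu/2}\tau .
\]
We choose $\eta$ so that this is less than $\lambda\tau$. Then $Y(\tau)=(1-2\lambda)X$, and $e^{-\eta Y/2}\le\delta^2$ throughout.

Let $F=f-M$, so that $DF=Q(f,F)+Q(F,M)$. We claim that
\begin{equation}\label{claim}
|F|<U:=\delta W+e^{-\eta Y(t)}Z\qquad\text{for }E\le X,\quad(1-\lambda)\tau\le t\le\tau .
\end{equation}
Use \eqref{hyp} with $\eps=\eta\lambda/2$, so that $|F|/M\le Ce^{\eps E}$ for $E\le X$. The inequality in \eqref{claim} holds in three regions:
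\begin{itemize}
\item for $E\le4Y_0$, by \eqref{conv}, since $M$ is bounded below there by a power of $\tau$;
\item for $(1-\lambda)X\le E\le X$, since $U/M\ge e^{\eta\lambda X}$;
\item at the initial time for $4Y_0\le E\le X$, since $U/M\ge e^{3\eta E/4}$.
\end{itemize}
If \eqref{claim} fails, there is thus a first contact $\pm F=U$ with $4Y_0<E<(1-\lambda)X$.

At that time write $F=F_1+F_2$, where $F_1=F\mathbf 1_{\{E\le X\}}$. Then $|F_1|\le U$. The function $F_2$ is bounded by $C\jb\cdot^{-d-4}e^{-(1-\eps)X}$ and vanishes within distance $1$ of $v$. By \eqref{K}, each of
\[
\iint f(p)|F_2(v+h)|\,k_u(dh)dp,\qquad|Q(F_2,U)|,\qquad|Q(F_2,M)|
\]
is at most $C|v|^\mu e^{-(1-\eps)X}$. Since $\pm F\le U+|F_2|$ everywhere and $f=M+F_1+F_2$, we obtain at the contact point
\[
\partial_tU\le Q(M,U)+\cQ(U,M)+\cQ(U,U)+C|v|^\mu e^{-(1-\eps)X}.
\]
The last term is at most $CX^2e^{-(\lambda-\eps)X}M=o(1)\delta W$. By \eqref{WZ}, $\cQ(U,U)\le C\delta X^4U=o(1)U$. Since $|v|\to\infty$ with $\tau$, estimates \eqref{W} and \eqref{Z} give
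\[
\eta Y'e^{-\eta Y}Z\ge\delta W+\tfrac13H(E,1-\eta)\,e^{-\eta Y}Z .
\]
If $E\ge Y/2$, this contradicts the definition of $Y$. If $E<Y/2$, the left side is at most $CX^2\delta^2M<\delta W$, which is again a contradiction. This proves \eqref{claim}.

At $t=\tau$ and $E\le(1-3\lambda)X$ we conclude that $|f/M-1|\le\tau^{-k}(1+X^2)+e^{-\eta\lambda X}$. The exponent $k$ was arbitrary.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm1}]
The upper bound in (a) is \eqref{up1}. For $\alpha<1$, the lower bound follows from \eqref{low} and Lemma \ref{lem:profile}(iii), with $a_0$ close to $\alpha$. For $\alpha=1$ it is Proposition \ref{prop:lower}(ii). If $\alpha>0$, then $E\le\Phi_\alpha/\alpha$, which gives the sharper lower bound. The other case of that bound is \eqref{low} with $a_0=0$.

In the region of (c) we have $\Phi_\alpha\le(1-c)E$ and $E\ge ct^\beta$, so (c) follows from \eqref{two}.

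For (b), choose $V<V'<V_\alpha$ and put $X=\frac12V'^2((1-\lambda)\tau)^\beta$. Then $\Phi_\alpha(t,E)\ge\min\{E,X\}$ for $t\ge(1-\lambda)\tau$, so \eqref{up1} implies \eqref{hyp}. For small $\lambda$ we have $(1-3\lambda)X\ge\frac12V^2\tau^\beta$, and Proposition \ref{prop:ratio} gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The two-sided bound consists of \eqref{up2} and Proposition \ref{prop:lower}(ii). Interpolating its upper half, with $\eps/2$ in place of $\eps$, against \eqref{conv} gives the weighted convergence. Finally, \eqref{up2} implies \eqref{hyp} for every $m$, so Proposition \ref{prop:ratio} gives the convergence of the ratio.
\end{proof}

\section{Examples and the proof of Corollary \ref{cor}}\label{sec:ex}

\textbf{Example 1: cutoff kernels.} For $\nu=0$ we have $\cA_\alpha(s)=\min\{1,\alpha+s\}$. Hence
\[
\Phi_\alpha=\min\big\{\tfrac12|v|^2,\ \tfrac\alpha2|v|^2+b_*t|v|^\gamma\big\},\qquad V_\alpha=\Big(\frac{2b_*}{1-\alpha}\Big)^{1/(2-\gamma)}.
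\]
The term $b_*t|v|^\gamma$ is the cost of avoiding all collisions up to time $t$.

\textbf{Example 2: inverse power laws.} For a force $r^{-n}$ in three dimensions with $n>5$, the exponents are $\gamma=\frac{n-5}{n-1}$ and $\nu=\frac2{n-1}$. The front moves like $t^{(n-1)/(n+1)}$. An angular cutoff would give $t^{(n-1)/(n+3)}$, so grazing collisions change the exponent itself. For $n=7$ and $\alpha=0$, the substitution $a=\sin^2\phi$ in \eqref{JSA} gives
\[
S=6\phi(\sin\phi\cos\phi)^{2/3},\qquad A=\sin^2\phi+4\phi\sin\phi\cos\phi .
\]
The front is at $4\phi\tan\phi=1$, which gives $s_0\approx1.59$.

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:reg}(b), $f(t)$ is bounded in $\mathcal S$ for $t\ge1/2$. The operator $Q$ is continuous from $\mathcal S\times\mathcal S$ to $\mathcal S$, so the equation gives the same bounds for all time derivatives. The mass is constant. Hence $f(1+\cdot)$ is regular, and the theorems apply.

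If $f(0)$ has a Gaussian moment, then $\sup_t\int fe^{aE}dv<\infty$ for some $a>0$, by \cite{Fo}. For $t\ge1$, the Lipschitz bound gives $f\ge f(t,v)/2$ on a ball of radius $cf(t,v)$ about $v$. Therefore $f(t,v)^4e^{aE/2}\le C$, and $\alpha>0$.
\end{proof}

\appendix

\section{Properties of the profile}\label{ap:profile}

Let $\alpha<1$, $\ell=a(1-a)$ and $m=\nu/\mu<1$. From $J'=1+m\ell'J/\ell$ we obtain
\begin{equation}\label{Aprime}
A'=\ell^{\nu/2}S'=\frac2\mu\Big(1+\frac\nu2\,\frac{\ell'}\ell\,(A-a)\Big).
\end{equation}
Since $\ell'/\ell>-1/(1-a)$, this is positive wherever $A\le1$. We have $J\le a/(1-m)$, and $(S,A)\to(0,\alpha)$ as $a\downarrow\alpha$. As $a\uparrow1$ we have $J\sim c(1-a)^m$, so $A>1$ near $1$. This gives the existence and uniqueness of $\hat a$, and the monotonicity of $S$ on $(\alpha,\hat a]$.

\begin{proof}[Proof of Lemma \ref{lem:profile}]
By \eqref{Aprime}, $\cA_\alpha'=\ell^{\nu/2}$ on $(0,s_\alpha)$. Hence $\partial_t\Phi_\alpha=H(E,a)$ and
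\[
\partial_E\Phi_\alpha=A-(1-\tfrac\mu2)S\ell^{\nu/2}=a .
\]
As $E$ grows, this slope equals $1$ up to the front, jumps to $\hat a$, and then decreases. Together with $J\le a/(1-m)$, this proves (i).

The scaling in \eqref{profile} gives $\Phi_\alpha=E\partial_E\Phi_\alpha+t\partial_t\Phi_\alpha/\beta$. So $0\le t\partial_t\Phi_\alpha\le\beta\Phi_\alpha$, which is (ii).

For fixed $a$, the point $(S(a),A(a))$ depends continuously on $\alpha$, and it lies on the graph of $\cA_\alpha$ whenever $A(a)<1$. The functions $\cA_\alpha$ are nondecreasing, $1$-Lipschitz, and take values in $[\alpha,1]$. These facts give (iii).

For $\alpha=0$ and $a\to0$ we have $J\sim\mu a/\gamma$. Thus $S\sim\frac2\gamma a^{1-\nu/2}$ and $A\sim\frac{2-\nu}\gamma a$, which gives (iv).
\end{proof}

\section{Proof of Proposition \ref{prop:lower}}\label{ap:lower}

We regard $f$ as periodic on $\R^d_x$. We write $\cC_r=\cC_r(t_0,x_0)=[t_0-r,t_0]\times B_r(x_0)$, always with $r\le t_0$. All balls are closed. By Definition \ref{def:reg} there is $c_*>0$ such that for each $(t_0,x_0)$ some $z\in B_{1/c_*}$ satisfies
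\begin{equation}\label{z}
f\ge c_*\quad\text{on }\cC_r\times B_r(z)\qquad\text{for }r\le c_* .
\end{equation}
The first lemma uses a barrier of the type introduced in \cite{IMS2}.

\begin{lemma}\label{lem:coll}
Let $L\ge2$ and $r,\varrho,\delta_1,\delta_2\in(0,1]$. Let $p_1,p_2,w\in B_L$ satisfy $(p_1-w)\cdot(p_2-w)=0$. If $f\ge\delta_i$ on $\cC_r\times B_\varrho(p_i)$ for $i=1,2$, then
\[
f\ge r'\delta_1\delta_2\quad\text{on }\cC_{r'}\times B_{\varrho/20}(w),\qquad r'=c(\varrho/L)^{2d+2}r .
\]
\end{lemma}

\begin{proof}
We may assume $|p_2-w|\le|p_1-w|$. Let $s=\varrho/10$. Let $u_0$ be the vector $p_1-w$ lengthened by $\varrho/2$, in any direction if $p_1=w$. Suppose $|v-w|\le s$ and $|u-u_0|\le s$. The projection of $p_2-w$ on $u^\perp$ is within $s$ of $p_2-w$. Every $h\in u^\perp$ within $s$ of this projection satisfies
\[
v+u\in B_\varrho(p_1),\qquad v+h\in B_\varrho(p_2),\qquad|h|\le|u|\le3L .
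\]
By \eqref{carl} and $b\ge b_0$, these pairs $(u,h)$ have $k_u(dh)du$-measure at least $m=c(\varrho/L)^{2d-1}$, and we may take $m\le1$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_{1/2}$ and supported in $B_1$. With $\tau=cr(\varrho/L)^3$ and $\omega=m\delta_1\delta_2/5$, consider on $[t_0-3\tau,t_0]$ the barrier
\[
\phi=\omega\Big(t-t_0-\tau+3\tau\,\chi\Big(\frac{x-x_0}r\Big)\chi\Big(\frac{v-w}s\Big)\Big)\le\frac{\delta_2}2 .
\]
It is negative initially and outside the support of the cutoffs. At a first contact, \eqref{touch} and \eqref{K} would give
\[
\tfrac52\omega-C\omega\tau s^{-\nu}L^\mu\le Q(f,f)\le D\phi\le\omega(1+C\tau L/r).
\]
This is false if the constant in $\tau$ is small. Hence $f\ge\phi$, and $\phi\ge\omega\tau$ on $\cC_\tau\times B_{s/2}(w)$.
\end{proof}

\begin{lemma}\label{lem:spread}
For each $\eps>0$ there are $C_\eps$ and $R_\eps$ with the following property. If $|v_0|\ge R_\eps$, $0<r\le1/|v_0|$, $0<\delta\le1$ and $f\ge\delta$ on $\cC_r\times B_r(v_0)$, then
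\[
f(t_0,x_0,w)\ge(r^{C_\eps}\delta)^{1+(1+\eps)|w|^2/|v_0|^2}\qquad\text{for all }w\in\R^d .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: filling a ball.} Take $z$ from \eqref{z}, and let $|w-z|\le(1-\eps)|v_0-z|$. Identify a plane through $z$, $v_0$ and $w$ with $\mathbb C$, with origin at $z$. Then $w=\lambda e^{i\Theta}v_0$, where $0\le\lambda\le1-\eps$ and $|\Theta|\le\pi$.

For any $p$, the point $\cos\vartheta\,e^{i\vartheta}p$ sees $p$ and $z$ at a right angle. Fix $n\ge3$ with $\cos^n(\pi/n)\ge1-\eps$. We reach $w$ from $v_0$ by $n$ such steps with $\vartheta=\Theta/n$, followed by two steps with opposite angles that adjust the modulus. Apply Lemma \ref{lem:coll} at each step, with $p_2=z$ and $L=2/r$. For large $|v_0|$ this gives
\[
f\ge\delta_0\quad\text{on }\cC_{r_0}\times B_R,\qquad\delta_0=r^{C_\eps}\delta,\quad r_0=r^{C_\eps},\quad R=(1-2\eps)|v_0| .
\]

\emph{Step 2: adding energies.} Let $R_j=R-1+2^{-j}$, and define
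\[
r_{j+1}=c(4^{-j-1}/R)^{2d+2}r_j,\qquad\delta_{j+1}=r_{j+1}^{2^{-j}}\delta_j .
\]
We show by induction on $j$ that $f\ge\delta_j^n$ on $\cC_{r_j}\times B_{\sqrt nR_j}$ for $1\le n\le2^j$.

Let $2^j<n\le2^{j+1}$, and write $n=n_1+n_2$ with $1\le n_i\le2^j$. Any $w\in B_{\sqrt nR_{j+1}}$ is a sum $p_1+p_2$ with $p_1\perp p_2$ and $|p_i|\le\sqrt{n_i}R_{j+1}$. Lemma \ref{lem:coll}, with $\varrho=2^{-j-1}$ and $L=2^{j+1}R$, gives $f\ge r_{j+1}\delta_j^n\ge\delta_{j+1}^n$. This completes the induction.

Since $|\log r_{j+1}|\le|\log r_0|+C(j+1)^2\log R$, we have $\inf_j\delta_j\ge r_0^2R^{-C}\delta_0$. As $R\le1/r$, it follows that $f(t_0,x_0,w)\ge(r^{C_\eps}\delta)^n$ whenever $|w|\le\sqrt n(R-1)$, with a larger $C_\eps$. Take the least such $n\ge1$ and rename $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
(i) Lemma \ref{lem:coll} with $p_1-z\perp p_2-z$ and $w=p_1+p_2-z$ turns a lower bound on $B_R(z)$ into one on $B_{5R/4}(z)$. Starting from \eqref{z}, a fixed number of steps gives the hypothesis of Lemma \ref{lem:spread} with $\eps=1$, uniformly for $t_0\ge1$. Neither lemma uses \eqref{conv}, which is therefore available from now on.

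(ii) Fix a large $v_0$ and let $r=1/|v_0|$. By \eqref{conv}, $f\ge M(v_0)/10$ on $\cC_r\times B_r(v_0)$ for all large $t_0$ and all $x_0$. Lemma \ref{lem:spread} gives a Maxwellian lower bound whose rate tends to $1+\eps$ as $|v_0|\to\infty$.

(iii) Choose $\alpha<a_1<a_2<a$. There are points $(t_0,x_0,v_0)$, with $|v_0|$ arbitrarily large, at which $f\ge\delta:=e^{-a_1E(v_0)}$. Fix $k$, and let $\Pi$ be the Taylor polynomial of degree $k-1$ of $f$ at such a point. If $\zeta=c_k\delta^{1/k}$ with $c_k$ small, then $|f-\Pi|\le\delta/4$ on the box $[t_0,t_0+\zeta]\times B_\zeta(x_0)\times B_\zeta(v_0)$.

By equivalence of norms on polynomials, $|\nabla\Pi|\le C_k\zeta^{-1}\max|\Pi|$ on this box. Hence $|\Pi|\ge\delta/2$ on a subset $\cC_{2r}(t_1,x_1)\times B_r(v_1)$ of the box, where $r=c'_k\zeta$. Since $f\ge0$, we have $f\ge\delta/4$ there. Apply Lemma \ref{lem:spread} at the points $(t_1,x)$ with $|x-x_1|\le r$. The resulting rate tends to $(1+\eps)(1+C_\eps/k)a_1$ as $|v_0|\to\infty$. Choosing $\eps$, then $k$, then $v_0$, we obtain $c'>0$ with
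\[
f(t_1,x,v)\ge c'e^{-a_2E(v)}\qquad\text{for }|x-x_1|\le r,\quad v\in\R^d .
\]

It remains to carry this bound to every point of the torus. We do so along free trajectories, as in \cite{Mo05,HST}. Fix $0<\eta\le r$ with $a_3=(1+\eta)^2a_2<a$. Every point of $\T^d$ has a representative $y$ with $1\le|y-x_1|\le C_d$. For small $T$ let $w=(y-x_1)/T$ and $\delta_T=c'e^{-a_3E(w)}$. On $[t_1,t_1+T]$ set
\[
G=\exp\big(-|v-w|^2-T^{-2}|x-x_1-(t-t_1)v|^2\big),\qquad\phi=\delta_T\big(e^{-\Lambda(t-t_1)}G-e^{-\eta^2/T^2}\big).
\]
The set $\{\phi\ge0\}$ is compact, $|v-w|\le\eta|w|$ on it, and $\phi<f$ at $t=t_1$. We have $DG=0$ and $G(v+h)+G(v-h)\ge2G(v)e^{-2|h|^2}$. By \eqref{touch} and \eqref{K}, no contact is possible if $\Lambda=CT^{-\mu}$ with $C$ large. Thus $f\ge\phi$.

Since $\mu<3$, we have $\Lambda T=o(T^{-2})$ as $T\to0$. Moreover $G\ge c$ on the set $\cC_{T^2}(t_1+T,y)\times B_{T^2}(w)$. On this set we therefore have $f\ge e^{-(a_3+o(1))E(w)}$, uniformly in $y$. Apply Lemma \ref{lem:spread} once more, with $(1+\eps)a_3<a$ and $T$ small. It gives $f(t_1+T,y,v)\ge ce^{-aE(v)}$ for all $y$ and $v$.
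\end{proof}

\end{document}
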